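# Optimal regret for online portfolio selection with horizon-free running time

Claude

*Autonomous unpublished manuscript*

## Abstract

We give a deterministic algorithm for Cover's online portfolio problem with the minimax-optimal regret $O(d\log T)$ and amortized time $O(d^2\log d)$ per round, with no assumption on the returns. The fastest previous algorithm with this regret takes time $\tilde O(d^2T)$ per round. Against an oblivious market and for $T\ge\mathrm{poly}(d)$, a randomized variant has expected regret $O(d\log T)$ and amortized time $O(d)$, the time needed to read the input. Both results extend to online learning of quantum states with logarithmic loss. The algorithm is a Gauss–Newton recursion that deletes a curvature term once it becomes inaccurate, and each deletion earns enough negative regret to pay for itself.

## 1. The problem and the results

Let $d\ge2$. Let $\mathcal S$ be one of the following real vector spaces, with $\langle a,b\rangle=\operatorname{tr}(ab)$ and dimension $n$:

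* the real diagonal $d\times d$ matrices (**portfolios**, $n=d$);
* the Hermitian $d\times d$ matrices (**quantum states**, $n=d^2$).

Put $\Delta=\{x\in\mathcal S:x\succeq0,\ \operatorname{tr}x=1\}$. In round $t$ the learner plays $x_t\in\Delta$ and then sees an arbitrary nonzero $a_t\succeq0$ in $\mathcal S$. The regret is
$$\mathrm{Reg}_T=\max_{u\in\Delta}\sum_{t=1}^T\log\frac{\langle a_t,u\rangle}{\langle a_t,x_t\rangle}.$$
Time is counted in real arithmetic operations, including roots and logarithms. In the quantum case an eigendecomposition counts as $O(d^3)$ operations.

### Previous results

For portfolios the minimax regret is $\Theta(d\log T)$ for large $T$ [2, 3]. Attaining it efficiently is a long-standing open problem [6, 7, 10], still described as open in October 2026 [12]. The Online Newton Step [5] is fast, but its regret grows with a bound on the gradients, and no such bound exists here. The table assumes $T\ge d$.

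| Algorithm | Regret | Time per round |
|---|---|---|
| Universal Portfolio [2, 4] | $d\log T$ | $\mathrm{poly}(d,T)$ |
| VB-FTRL [10] | $d\log T$ | $\tilde O(d^2T)$ |
| BISONS [8] | $d^2\log^2T$ | $\tilde O(\mathrm{poly}(d))$ |
| Damped ONS [9] | $d^2\log^5T$ | $\tilde O(d^3)$ |
| Soft-Bayes [14] | $\sqrt{dT\log d}$ | $O(d)$ |
| **Theorem 1** | $d\log T$ | $O(d^2\log d)$ amortized |
| **Corollary 2** ($T\ge d^2\log d$) | $d^2\log d\,\log T$ | $O(d)$ amortized |
| **Theorem 3** (oblivious market, $T\ge d^{24}$) | $d\log T$ expected | $O(d)$ expected, amortized |

For quantum states, Tseng, Chen, Xiao and Li [11] obtain regret $O(d^2\log(T+d))$ in time $O(Td^8+d^{10})$ per round. With time $\mathrm{poly}(d,\log T)$, the best known regret was $O(d^3\log^2T)$ [8]. The exponent $2$ is necessary [12], and a matching $\Omega(d^2\log T)$ bound is reported in [13].

### New results

**Theorem 1.** There is a deterministic algorithm, which does not need to know $T$, such that for every sequence $(a_t)$ and every $T$,
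$$\mathrm{Reg}_T=O(n\log(T+n)).$$
Its first $T$ rounds take total time $O((T+n)\,n^2\log n)$. A variant with the same regret bound takes time $O(n^3\log^2(T+n))$ in every round. Both use memory $O(n^3\log^2(T+n))$.

For quantum states this gives regret $O(d^2\log T)$ in amortized time $O(d^4\log d)$.

**Corollary 2.** There is a deterministic algorithm with regret $O(n^2\log n\,\log(T+n))$ and total time $O(nT+n^3\log n)$.

**Theorem 3.** Given $T\ge n^{24}$, there is a randomized algorithm that, on every sequence $a_1,\dots,a_T$ fixed in advance, has $\mathbb E\,\mathrm{Reg}_T=O(n\log T)$ and expected total time $O(nT)$.

Jézéquel, Ostrovskii and Gaillard [10] suggested that $O(d^2)$ per round is the best one could hope for with optimal regret. Theorem 1 reaches this up to a factor $\log d$, and Theorem 3 goes below it for oblivious markets and long horizons.

### The idea and its sources

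We start from the stochastic Gauss–Newton method that Bercu, Bigot, Gadat and Siviero [1] designed for optimal transport. Its preconditioner is a sum of gradient outer products plus a regularizer that changes one coordinate at a time, so the inverse is maintained by rank-one updates. Its analysis rests on the outer products being dominated by the true curvature. In online learning, outer-product preconditioners go back to [5].

For logarithmic loss, the domination holds only near the point where each gradient was taken. We enforce it term by term: when the iterate has moved too far for a term, we replace that quadratic by its tangent. This does not move the iterate. It lowers the log-determinant of the preconditioner slightly, but by then the gap between the true loss and its model more than covers the cost. A small bump added to the logarithmic barrier makes updates of the regularizer pay for themselves in the same way.

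We also borrow several known ideas:

* logarithmic barriers with restarts on negative regret [6, 8];
* linear continuation of a quadratic surrogate, used in [8] as a proof device;
* taking one Newton step per round [9];
* log-determinant potentials [10, 15] and lazy rescaling [16];
* online row sampling [17] and spanner bundles [18], which inspired the filter in Section 4.

## 2. The core recursion

### Notation

Let $V=\{v\in\mathcal S:\operatorname{tr}v=0\}$ and
$$k=n/d,\qquad \lambda=20000\,k,\qquad P=\lambda d=20000\,n .$$
For $y\succ0$ define the dual pair of norms $|v|_y=\|y^{-1/2}vy^{-1/2}\|_F$ and $|g|_y^*=\|y^{1/2}gy^{1/2}\|_F$. We use three elementary facts.

* **(F1)** If $b\succeq0$, then $|b|^*_y\le\langle b,y\rangle$.
* **(F2)** If $y\preceq\alpha y'$, then $|g|_y^*\le\alpha|g|_{y'}^*$ and $|v|_{y'}\le\alpha|v|_y$.
* **(F3)** If $\psi$ is $c$-Lipschitz on an interval containing the spectra of $z$ and $z'$, then $\|\psi(z)-\psi(z')\|_F\le c\|z-z'\|_F$.

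For (F3), note that in orthonormal eigenbases $(p_i)$ and $(p'_j)$ the squared left side is $\sum_{i,j}(\psi(z_i)-\psi(z_j'))^2|p_i^*p_j'|^2$.

With $s=|z-1|$, define
$$h(z)=\begin{cases}200s^2,&s\le1/20,\\ 1-200(1/10-s)^2,&1/20\le s\le1/10,\\ 1,&s\ge1/10.\end{cases}$$
Then $0\le h\le1$ and $|h'|\le20$, and $h'$ is $400$-Lipschitz. For an *anchor* $y\succ0$, put $z=y^{-1/2}xy^{-1/2}$ and
$$R_y(x)=-\lambda\log\det x-9k\operatorname{tr}h(z),$$
$$w=w_y(x)=-\nabla R_y(x)=y^{-1/2}\bigl(\lambda z^{-1}+9k\,h'(z)\bigr)y^{-1/2}.$$

### State

The state consists of a point $x$, an anchor $y$, the sum of the linear terms $G_1,G_2,\dots\in\mathcal S$ received so far, and a collection of *rows* $(f,W)$ with $f\in\mathcal S$ and weight $W\ge1$. Initially $x=y=I/d$, and there are no linear terms or rows.

Each row is *active* or *retired*. The *residual* of an active row is $\xi=\langle f,x\rangle$, which changes with $x$. The residual of a retired row is frozen at its value on retirement. Define
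$$g=\sum_jG_j-\frac14\sum_{\text{all rows}}W\xi f,\qquad Q=\sum_{\text{all rows}}W\xi^2,$$
$$H[v]=\lambda|v|_y^2+\frac14\sum_{\text{active rows}}W\langle f,v\rangle^2\qquad(v\in V).$$
Let $M$ be the inverse of the form $H$ on $V$, extended to $\mathcal S$ by $MI=0$. For $b\in\mathcal S$,
$$\|b\|_M:=\langle b,Mb\rangle^{1/2}=\max\{\langle b,v\rangle:v\in V,\ H[v]\le1\}\le|b|_y^*/\sqrt\lambda. \tag{1}$$

### One step

Step $j$ receives $G_j$ with $\langle G_j,x\rangle=0$, and one or two rows with $f+I\succeq0$ and $\langle f,x\rangle=0$. Using $M$ from the start of the step, put
$$\gamma_j=\|G_j\|_M,\qquad Z_j=\sum_{\text{new rows}}W\|f\|_M^2 .$$
The step is *admissible* if $\gamma_j\le2/\sqrt\lambda$ and $Z_j\le1/2$. It has four stages, and $g,w,H,M$ always refer to the current state.

1. **Insert.** Add $G_j$ and the new rows, which are active.
2. **Move.** Set $v=M(g+w)$ and $x\leftarrow x+v$. Write $\delta_j=H[v]^{1/2}$.
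3. **Retire.** Retire any set of active rows that includes all those with $|\xi|>3/4$ and none with $|\xi|<1/2$.
4. **Re-anchor.** Write $y=KK^*$ and $x=K\operatorname{diag}(z_i)K^*$, with $K$ diagonal in the portfolio case. For each $i$ with $|z_i-1|\ge1/10$, multiply column $i$ of $K$ by $\sqrt{z_i}$. Set $y=KK^*$.

Let $J$ be the total number of columns rescaled so far.

For any factorization as in stage 4,
$$w=K^{-*}\operatorname{diag}\bigl(\lambda/z_i+9k\,h'(z_i)\bigr)K^{-1}.$$
Rescaling column $i$ replaces $z_i$ by $1$. The derivative $h'$ vanishes at both values, while $h$ drops from $1$ to $0$. Therefore **stages 3 and 4 do not change $x$, $g$, $Q$ or $w$, and each rescaled column raises $R_y(x)$ by exactly $9k$.**

**Lemma 4.** Put $\delta_0=0$. Initially, and after step $j$ of any admissible sequence:

(a) $\operatorname{tr}x=1$ and $0.9y\preceq x\preceq1.1y$.

(b) Active rows have $|\xi|\le3/4$, and retired rows have $1/2\le|\xi|\le1$.

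(c) There is $e\in\mathcal S$ with $g+w-e\in\mathbb RI$ and $|e|_y^*\le\sqrt\lambda\,\delta_j/2$.

(d) For $j\ge1$, $\delta_j\le\gamma_j+\delta_{j-1}/2\le4/\sqrt\lambda$. Consequently $\sum\delta_j^2\le4\sum\gamma_j^2$.

Moreover, every move satisfies $R_y(x+v)\ge R_y(x)-\langle w_y(x),v\rangle$.

*Proof.* Initially $g=0$ and $w=\lambda dI$, so take $e=0$. Assume the claims before step $j$. By (a), (b) and (F1), every active row, including a new one, satisfies
$$|\langle f,v'\rangle|=|\langle f+I,v'\rangle|\le\langle f+I,y\rangle|v'|_y\le\tfrac74\cdot\tfrac{10}9|v'|_y\le2|v'|_y\qquad(v'\in V). \tag{2}$$
After insertion, $g+w$ equals $G_j+e$ modulo $\mathbb RI$. Insertion only increases $H$, so (1) and (c) give $\delta_j\le\gamma_j+\delta_{j-1}/2\le4/\sqrt\lambda$. The last claim of (d) follows from the triangle inequality in $\ell^2$.

Hence $|v|_y\le4/\lambda$. During the move the spectrum of $z$ stays in $[8/9,10/9]$, and by (2) residuals change by at most $8/\lambda$. Stages 3 and 4 then restore (b) and (a).

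For (c), put
$$e'=w_y(x+v)-w_y(x)+\lambda y^{-1}vy^{-1}.$$
The move changes $g+w$ by
$$e'-\lambda y^{-1}vy^{-1}-\tfrac14\sum_{\text{active}}W\langle f,v\rangle f .$$
As a functional on $V$, the last two terms equal $-Hv$, which cancels the old $g+w$. So the new $g+w$ equals $e'$ modulo $\mathbb RI$.

Let $z'$ be the value of $z$ after the move. Then $y^{1/2}e'y^{1/2}=\psi(z')-\psi(z)$, where $\psi(s)=\lambda(s+1/s)+9k\,h'(s)$. On $[8/9,10/9]$ the Lipschitz constant of $\psi$ is at most $\frac{17}{64}\lambda+3600k\le0.45\lambda$. By (F3),
$$|e'|^*_y\le0.45\lambda|v|_y\le0.45\sqrt\lambda\,\delta_j .$$
The new anchor is at most $\frac{10}9y$, so (F2) gives (c).

Finally, the same estimate with $sv$ in place of $v$ gives
$$\langle w_y(x+sv)-w_y(x),v\rangle\le(0.45-1)\lambda s|v|_y^2\le0\qquad(0\le s\le1).$$
Integrating over $s$ proves the last assertion. ∎

By (1), (F1) and (a), any $f$ with $f+I\succeq0$ and $\langle f,x\rangle=0$ at the start of a step satisfies
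$$\|f\|_M\le\frac{10}{9\sqrt\lambda}. \tag{3}$$

## 3. The main inequality

Fix an integer $N\ge n$. Define
$$\Delta_N=\{(1-1/N)u+I/(dN):u\in\Delta\},$$
$$U=\max_{u\in\Delta_N}\langle g,u\rangle+\frac Q{16},\qquad \mu=\frac1{d\,\lambda_{\min}(x)}\ge1 .$$
The maximum equals $(1-1/N)\lambda_{\max}(g)+\operatorname{tr}(g)/(dN)$, so $U$ is easy to compute.

The number $U$ will certify the regret. Let $\varphi(r)=r-\log(1+r)$. For $|\xi|\le1$, $\theta=1-\xi/4$ and $r>-1$,
$$\log(1+r)\le\theta(1+r)-1-\log\theta\le\theta r+\xi^2/16 .$$
Thus $\varphi(r)\ge\xi r/4-\xi^2/16$. Applying this to each row with its own residual gives
$$\Phi(u):=\sum_j\langle G_j,u\rangle-\sum_{\text{all rows}}W\varphi(\langle f,u\rangle)\le U\qquad(u\in\Delta_N). \tag{4}$$

**Lemma 5.** After any sequence of admissible steps whose rows have total weight at most $N$,
$$U+\frac Q{32}+kJ+\frac\mu N+\sum_j(7Z_j-4\gamma_j^2)\le C_0\,n\log N,\qquad C_0=280000 .$$

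*Proof.* We combine three estimates.

*The value of the model.* Let $F=-\langle g,x\rangle-Q/8+R_y(x)$. Explicitly,
$$F=-\sum_j\langle G_j,x\rangle+\frac18\sum_{\text{active}}W\langle f,x\rangle^2+\sum_{\text{retired}}W\Bigl(\frac{\xi\langle f,x\rangle}4-\frac{\xi^2}8\Bigr)+R_y(x),$$
and its gradient in $x$ is $-(g+w)$.

Insertion and retirement preserve the value of $F$. By convexity of the quadratic terms and the last assertion of Lemma 4, a move lowers $F$ by at most $\langle g+w,v\rangle=\delta_j^2$. Each rescaled column raises $F$ by $9k$. Initially $F=P\log d$, and always $R_y(x)\le P\log(d\mu)$. With Lemma 4(d) this gives
$$\langle g,x\rangle+\frac Q8+9kJ\le4\sum_j\gamma_j^2+P\log\mu. \tag{5}$$

*The determinant.* We track $\log\det H$ on $V$.

* Insertion raises it by at least $\log(1+Z_j/4)\ge7Z_j/32$. Here we use $Z_j\le1/2$ and $\det(I+A)\ge1+\operatorname{tr}A$ for $A\succeq0$.
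* Retiring a row lowers it by $\log(1+W\|f\|_{M'}^2/4)$, where $M'$ is the inverse after removal. The remaining form is at least $\lambda|\cdot|_y^2$, so (2) gives $\|f\|_{M'}^2\le4/\lambda$. The loss is therefore at most $W/\lambda\le4W\xi^2/\lambda$.
* For re-anchoring, write $|v|_y^2=\|K^{-1}vK^{-*}\|_F^2$ as a sum of squares of real linear forms. Rescaling column $i$ multiplies one square by $z_i^{-2}$ and $2k-2$ squares by $z_i^{-1}$. Multiplying one square by $\alpha<1$ is a rank-one change that leaves the form at least $\alpha H$, so it multiplies the determinant by at least $\alpha$. The loss per column is at most $2k\log(10/9)\le2k/9$.

Initially $H[v]=\lambda d^2\|v\|_F^2$. At the end, (2), (F2) and Lemma 4(a) give
$$H[v]\le(\lambda+N)|v|_y^2\le(\lambda+N)(1.1\,d\mu)^2\|v\|_F^2\le N\mu^2\cdot\lambda d^2\|v\|_F^2 .$$
Therefore
$$7\sum_jZ_j\le32n\log(N\mu^2)+\frac{128}\lambda Q+\frac{64}9kJ. \tag{6}$$

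*The comparator.* Take $e$ from Lemma 4(c), so that $|e|_y^*\le2$. The matrix $y^{1/2}(w-e)y^{1/2}$ differs from $\lambda z^{-1}$ by at most $180k+2\le\lambda/100$ in operator norm. Hence
$$\tfrac\lambda2x^{-1}\preceq w-e\preceq2\lambda x^{-1}.$$
Every $u\in\Delta_N$ satisfies $u\succeq I/(dN)$, and $\operatorname{tr}x^{-1}\ge d\mu$. Thus
$$\langle g,u-x\rangle=\langle w-e,x-u\rangle\le2P-\frac{\lambda\mu}{2N}. \tag{7}$$

Add (5), (6) and (7), and use $128/\lambda\le1/32$ and $64n\le P$:
$$U+\frac Q{32}+kJ+\sum_j(7Z_j-4\gamma_j^2)\le2P+2P\log\mu+32n\log N-\frac{\lambda\mu}{2N}.$$
Now $2P\log\mu\le2P\log(8dN)+\lambda\mu/(4N)$. Also $8dN\le N^5$ and $2\le3\log N$. So the right side is at most $14P\log N-\mu/N$. ∎

## 4. Implementation

A *run* is a sequence of $\tau$ admissible steps from the initial state, with total row weight at most $N$, whose last step is cut off after the move. It has *budget* $L$ if every other step ends with
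$$Q,\quad kJ,\quad \mu/N,\quad \sum_jZ_j\quad\text{all at most }L. \tag{8}$$
We assume that $L$ is known in advance, $L\ge n\log N$, and $\log L=O(\log N)$.

The left side of Lemma 5 and the quantities in (8) are determined once the move is made. They do not depend on which rows are then retired. We may therefore use (8) while implementing stage 3 of the same step.

Call a step *plain* if it receives a single row $(f,1)$ and $G_j=f$. Plain steps have $Z_j=\gamma_j^2$, and they are admissible by (3).

**Lemma 6.** A run with budget $L$ can be implemented in memory $O(nL^2)$ with either of the following guarantees.

(a) Initialization and each step take time $O(nL^2)$.

(b) If all steps are plain and $m=\min(\tau,L^2)$, the total time is
$$O\bigl((\tau+L)n^2+mn^2\log L+(n+\log L)L\sqrt{\tau m}\bigr).$$

*Proof.* **Linear algebra.** Store $M$, the sum $\sum G_j$, the operator $\sum_{\text{active}}Wf\otimes f$, and the sums of $W\xi f$ and $W\xi^2$ over retired rows. Then $g,Q,U,w$ and the move are computable in time $O(n^2)$.

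Every change to $H$ is a sequence of rank-one changes through positive definite forms. Each is applied to $M$ in time $O(n^2)$ by the Sherman–Morrison formula. At most $4Q\le4L$ rows are retired, so stages 3 and 4 cause at most $4L+(2k-1)J\le6L$ rank-one changes in the whole run. It remains to find the rows to retire.

**Only $O(L^2)$ rows need to be stored individually.** Keep $q$ initially empty *layers*, where $q$ is a power of two in $(48L,96L]$. Layer $i$ has the operator
$$A_i=\tfrac1{20}\mathrm{Id}+\sum_{f\text{ in layer }i}f\otimes f\quad\text{on }\mathcal S.$$
Keep partial sums of the $A_i^{-1}$ in a binary tree. For each new row, test whether
$$\frac1q\sum_i\langle f,A_i^{-1}f\rangle\le1 .$$
If so, do not store the row individually. It remains in the aggregate sums and stays active. Otherwise descend the tree to a layer with $\langle f,A_i^{-1}f\rangle>1$, store the row there, and update the tree. The test costs $O(n^2)$, and storing a row costs $O(n^2\log L)$.

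Each stored row at least doubles some $\det A_i$. A new row has $\operatorname{tr}(f+I)\le d\mu$, so $\|f\|_F\le2dNL$. There are at most $N$ rows in total. Each layer therefore holds $O(n\log N)=O(L)$ rows, and the total memory is $O(nL^2)$.

We check that an unstored row $f$ never needs retirement. The $A_i$ only increase, so at all later times more than $24L$ layers satisfy $\langle f,A_i^{-1}f\rangle\le2$. At the start of any stage 3, at most $4L$ layers contain a retired row, and at most $20L$ layers have $\sum\xi^2>1/20$. So some layer has $\langle f,A_i^{-1}f\rangle\le2$ and neither defect. Since $\|x\|_F\le1$,
$$\langle f,x\rangle^2\le\langle f,A_i^{-1}f\rangle\,\langle x,A_ix\rangle\le2\bigl(\tfrac1{20}+\tfrac1{20}\bigr)<\tfrac14 .$$
Inspecting every stored row in every step now proves (a).

**Lazy inspection.** For (b), maintain a number $\sigma_f\ge\|f\|_M^2$ for each of the $O(m)$ stored active rows. Initialize it to $Z_j$. When $H$ increases, leave it alone.

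When a rank-one change decreases $H$ to $H'$, the inverse becomes $M'=M+p\otimes p$ for some $p\in V$. Add $\langle f,p\rangle^2$ to each $\sigma_f$. Since $p\otimes p\preceq M'$, we have $H'[p]\le1$, so the increments sum to at most $4H'[p]\le4$. Hence at all times
$$\sum_f\sigma_f\le L+4\cdot6L=25L .$$

Move $j$ changes the residual of $f$ by at most $\sqrt{\sigma_f}\,\delta_j$. Inspect $f$ when the sum of these bounds since its insertion or last inspection reaches $1/4$, and retire it if $|\xi|\ge1/2$. This obeys the rule of stage 3. By Cauchy–Schwarz and $\sum\delta_j^2\le4\sum Z_j\le4L$, the number of inspections is at most
$$4\sum_{j<\tau}\delta_j\sum_f\sqrt{\sigma_f}=O\bigl(\sqrt{\tau L}\,\sqrt{mL}\bigr).$$

To schedule the inspections, use $\sum_j\delta_j$ as a clock and keep each row's due time in a heap. An inspection costs $O(n+\log L)$. Each of the at most $6L$ decreases of $H$ costs $O(nm)$ to update the $\sigma_f$ and the due times and to rebuild the heap. Since $m\le\sqrt{\tau m}$, part (b) follows. ∎

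## 5. The deterministic algorithm

The algorithm performs consecutive runs of plain steps. It keeps a horizon $N$ and a balance $S$, initially $N=n$ and $S=0$.

In round $t$, play the current $x$. After seeing $a_t$, perform stages 1 and 2 of a plain step with
$$f_t=a_t/\langle a_t,x\rangle-I .$$
Then apply the first rule that fits.

1. If $S+U+2\le-n\log d$, start a new run with $(S,N)\leftarrow(0,n)$.
2. If the run has lasted $N$ rounds, start a new run with $(S,N)\leftarrow(S+U+2,\,N^2)$.
3. Otherwise complete the step.

**Proof of Theorem 1.** *Regret.* Within a run,
$$\Phi(u)=\sum_t\log(1+\langle f_t,u\rangle)=\sum_t\log\frac{\langle a_t,u\rangle}{\langle a_t,x_t\rangle}.$$
Replacing $u\in\Delta$ by $(1-1/N)u+I/(dN)$ lowers this sum by at most $N\log\frac N{N-1}\le2$. By (4), the regret of the run is at most $U+2$.

It follows by induction that $S$ bounds the total regret of all earlier runs. Lemma 5 gives $U\le C_0n\log N$. Since rule 2 doubles $\log N$, another induction gives $S\le2C_0n\log N$. Up to time $T$ we have $N\le\max(n,T^2)$. Hence
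$$\mathrm{Reg}_T\le S+U+2\le8C_0\,n\log(T+n).$$

*Budget.* Whenever a step is completed,
$$U>-S-2-n\log d\ge-3C_0n\log N .$$
By Lemma 5 and $Z_j=\gamma_j^2$, the run has budget $L=128C_0n\log N$. Lemma 6 gives the memory bound, and part (a) gives the variant with worst-case time per round.

*Total time.* Since $\langle a_t,x\rangle\le\operatorname{tr}a_t$, after $\tau$ rounds of a run we have $U\ge\Phi(I/d)\ge-\tau\log d$. So rule 1 never applies when $N=n$, and every finished run with $N=n$ has $n$ rounds. Every run with $N>n$ immediately follows a run of $\sqrt N\ge n$ rounds.

Apply Lemma 6(b) to a run of length $\tau$.

* If $N\le n^{20}$, then $L=O(n\log n)$ and the cost is $O((\tau+n)n^2\log n)$. The extra $n$ is charged to the length of this run or of its predecessor, except possibly for the last run.
* If $N>n^{20}$, use $m\le L^2$ and the AM–GM inequality to bound the cost by $O(\tau n^2+L^4\log^2L)$. Here $L=O(N^{1/20}\log N)$, so the second term is $O(\sqrt N)$. It is charged to the preceding run.

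The total is $O((T+n)n^2\log n)$. ∎

**Proof of Corollary 2.** Play each point $x$ of the algorithm above for $B=\lceil n\log n\rceil$ consecutive rounds. Then feed it the average $\bar b$ of the matrices $a_t/\langle a_t,x\rangle$ from those rounds, padding an incomplete last block with copies of $I$. We have $\langle\bar b,x\rangle=1$, and by concavity the regret of the block against $u$ is at most $B\log\langle\bar b,u\rangle$. Apply Theorem 1 to the $\lceil T/B\rceil$ blocks. ∎

**Remark (exp-concave losses).** Let $\ell_t$ be any $\alpha$-exp-concave loss on $\Delta$, with gradient $\nabla_t$ at $x_t$. Put $a_t=(1+\alpha\langle\nabla_t,x_t\rangle)I-\alpha\nabla_t$. Concavity of $e^{-\alpha\ell_t}$ gives $\langle a_t,u\rangle\ge e^{\alpha(\ell_t(x_t)-\ell_t(u))}$ on $\Delta$. Thus $a_t\succeq0$, and $\langle a_t,x_t\rangle=1$. Theorem 1 then gives regret $O(\alpha^{-1}n\log(T+n))$ with no Lipschitz assumption.

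## 6. Optimal regret in linear time

We now update the state only once per batch of rounds and sample the curvature. Batching creates cross terms in $\gamma_j^2$. We cancel them in expectation by a random rank-one correction to the point played.

### The algorithm

Let
$$N=T\ge n^{24},\qquad B=\Bigl\lceil \frac{T^{1/4}}{200n}\Bigr\rceil .$$
Fix $\Lambda=O(n^2\log^2T)$ that bounds the regret in Corollary 2 over any sequence of at most $T$ rounds. The algorithm performs a single run. It may at some point *switch*, which means using Corollary 2 for all remaining rounds.

At the start of a batch, compute an $H$-orthonormal basis $(o_i)$ of $V$. Draw independent copies $\zeta_0,\dots,\zeta_{48}$ of $\zeta=\sum_i\eta_io_i$, where the $\eta_i$ are independent and uniform on $[-\sqrt3,\sqrt3]$. Then
$$H[\zeta]\le3n,\qquad\mathbb E\,\langle f,\zeta\rangle\langle f',\zeta\rangle=\langle f,Mf'\rangle,\qquad\mathbb E\,\langle f,\zeta\rangle^4\le3\|f\|_M^4. \tag{9}$$

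The state stays fixed during the batch. Write $f_t=a_t/\langle a_t,x\rangle-I$, and let $G_{<t}$ be the sum of the $f_s$ from earlier rounds of the batch. In round $t$ play
$$\hat x_t=x+8c_t\zeta_0,$$
where $c_t$ is $\langle G_{<t},\zeta_0\rangle$ clipped to absolute value at most $\sqrt{3n}/(200n)$. Then $|\hat x_t-x|_y\le24/(200\sqrt\lambda)$. Hence $\hat x_t\in\Delta$ and $x/2\preceq\hat x_t\preceq3x/2$.

Round $t$ is *flagged* if $|\langle f_t,\zeta_i\rangle|>T^{-1/3}$ for some $1\le i\le48$. The batch ends after a flagged round, after $B$ rounds, or at time $T$. If it has $\ell$ rounds, form a step with the following input:

* the linear term $G_j=\sum_tf_t$, summed over the batch;
* the last $f_t$, as a row of weight $1$;
* if $\ell>1$, a uniformly random one of the other $f_t$, as a row of weight $\ell-1$.

If this step is inadmissible, switch. Otherwise insert, move, and compute
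$$Y=U+\sum_j(5Z_j-4\gamma_j^2).$$
If $Y\le-\Lambda$, switch. Otherwise complete the step and start a new batch.

### Proof of Theorem 3

By Lemma 5,
$$Y+Q/32+kJ+\mu/T+2\sum_jZ_j\le C_0n\log T. \tag{10}$$
So the run has budget $L=32(C_0n\log T+\Lambda)=O(n^2\log^2T)$. Each round costs $O(n)$, and by Lemma 6(a) each batch costs a further $O(nL^2)$.

**An ideal process.** Put $\beta_t=\|f_t\|_M$. Consider the process that behaves in the same way but also ends a batch whenever $\beta_t>T^{-1/4}$.

Condition on the state at the start of a batch. This determines $f_t$ for every round that the batch might contain. One coefficient of $\langle f_t,\zeta\rangle=\sum_i\langle f_t,o_i\rangle\eta_i$ has modulus at least $\beta_t/\sqrt n$, so this variable has density at most $\sqrt n/(2\beta_t)$. If $\beta_t>T^{-1/4}$, the probability that $f_t$ raises no flag is at most
$$(\sqrt n\,T^{-1/12})^{48}\le T^{-3}.$$
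A union bound over batches and rounds shows that the two processes, run with the same randomness, agree with probability at least $1-1/T$.

In the ideal process,
$$\|G_{<t}\|_M\le(B-1)T^{-1/4}\le\frac1{200n}, \tag{11}$$
so clipping never occurs. By (3),
$$\gamma_j\le\frac{10}{9\sqrt\lambda}+\frac1{200n}\le\frac2{\sqrt\lambda},\qquad Z_j\le\frac2\lambda+(B-1)T^{-1/2}\le\frac12 .$$
Thus all its steps are admissible, and (10) holds for it as well.

**Regret of the ideal process.** Let $u\in\Delta_T$ be the point obtained by shrinking a best comparator. It is nonrandom because the sequence is fixed in advance.

For batch $j$, condition on the past and on $\zeta_1,\dots,\zeta_{48}$. This fixes the rounds of the batch and their $f_t$. Only $\zeta_0$ and the sampled row remain random. The sampling is unbiased, so with sums taken over the batch,
$$\mathbb E\,Z_j=\sum_t\beta_t^2,\qquad\mathbb E\,[\text{increase of }\Phi(u)]=\sum_t\log\frac{\langle a_t,u\rangle}{\langle a_t,x\rangle}. \tag{12}$$

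Next, $\langle a_t,\hat x_t\rangle/\langle a_t,x\rangle=1+X_t$, where $X_t=8\langle G_{<t},\zeta_0\rangle\langle f_t,\zeta_0\rangle$ and $|X_t|\le1/2$. By (9), Cauchy–Schwarz and (11),
$$\sum_t\mathbb EX_t=8\sum_t\langle f_t,MG_{<t}\rangle=4\gamma_j^2-4\sum_t\beta_t^2,$$
$$\mathbb EX_t^2\le192\,\|G_{<t}\|_M^2\,\beta_t^2\le\beta_t^2 .$$
Since $\log(1+X)\ge X-X^2$ for $|X|\le1/2$,
$$\mathbb E\sum_t\log\frac{\langle a_t,\hat x_t\rangle}{\langle a_t,x\rangle}\ge4\gamma_j^2-5\,\mathbb EZ_j. \tag{13}$$

Define
$$D=\sum_{t\text{ before any switch}}\log\frac{\langle a_t,u\rangle}{\langle a_t,\hat x_t\rangle}+\Lambda\,\mathbf 1\{\text{switch}\}.$$
Subtract (13) from the second identity in (12), sum over the batches, and use (4). With $Y$ denoting its final value,
$$\mathbb ED\le\mathbb E\bigl[Y+\Lambda\,\mathbf 1\{\text{switch}\}\bigr]\le C_0n\log T .$$
The last inequality holds because $Y\le-\Lambda$ if there is a switch, and (10) applies otherwise.

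**Regret of the actual algorithm.** In either process, $\mathrm{Reg}_T\le D+2$. Before a switch, both $u$ and $\hat x_t$ lie between $I/(2dTL)$ and $I$. Hence $|D|=O(T\log T)$ always. The processes differ with probability at most $1/T$, so their values of $\mathbb ED$ differ by $O(\log T)$. This proves the regret bound.

**Time.** By (9), a flagged round has $\beta_t^2\ge T^{-2/3}/(3n)$, and so does a round with $\beta_t>T^{-1/4}$. In the ideal process, (12) gives
$$\mathbb E\sum_t\beta_t^2=\mathbb E\sum_jZ_j\le L+\tfrac12 .$$
Its expected number of batches is therefore at most
$$T/B+1+3nT^{2/3}(L+\tfrac12)=O(nT^{3/4}+nLT^{2/3}).$$
The expected number for the actual algorithm is larger by at most $1$.

Multiplying by $O(nL^2)$ and using $n\le T^{1/24}$, the expected cost of all state updates is
$$O\bigl((n^6T^{3/4}+n^8T^{2/3})\log^6T\bigr)=O(nT^{23/24}\log^6T)=O(nT).$$
The rounds after a switch cost $O(nT+n^3\log n)=O(nT)$. ∎

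## 7. Limitations

The constants are large and have not been optimized: the proof of Theorem 1 gives a regret constant of about $2\cdot10^6$, against $30$ for VB-FTRL. The exponent $24$ in Theorem 3 is also not optimized. We count exact arithmetic operations and do not analyse rounding. We do not know whether optimal regret is possible with $\tilde O(d^2)$ memory and $\tilde O(d^2)$ time in every round, or in $o(d^2)$ amortized time against an adaptive market.

## References

1. B. Bercu, J. Bigot, S. Gadat, E. Siviero. A stochastic Gauss-Newton algorithm for regularized semi-discrete optimal transport. arXiv:2107.05291.
2. T. Cover. Universal portfolios. *Mathematical Finance*, 1991.
3. E. Ordentlich, T. Cover. The cost of achieving the best portfolio in hindsight. *Mathematics of Operations Research*, 1998.
4. A. Kalai, S. Vempala. Efficient algorithms for universal portfolios. *JMLR*, 2002.
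5. E. Hazan, A. Agarwal, S. Kale. Logarithmic regret algorithms for online convex optimization. *Machine Learning*, 2007.
6. H. Luo, C.-Y. Wei, K. Zheng. Efficient online portfolio with logarithmic regret. NeurIPS 2018.
7. T. van Erven, D. van der Hoeven, W. Kotłowski, W. Koolen. Open problem: fast and optimal online portfolio selection. COLT 2020.
8. J. Zimmert, N. Agarwal, S. Kale. Pushing the efficiency-regret Pareto frontier for online learning of portfolios and quantum states. COLT 2022; arXiv:2202.02765.
9. Z. Mhammedi, A. Rakhlin. Damped online Newton step for portfolio selection. COLT 2022; arXiv:2202.07574.
10. R. Jézéquel, D. Ostrovskii, P. Gaillard. Efficient and near-optimal online portfolio selection. arXiv:2209.13932.
11. W.-F. Tseng, K.-C. Chen, Z.-H. Xiao, Y.-H. Li. Online learning quantum states with the logarithmic loss via VB-FTRL. arXiv:2311.04237.
12. Y.-H. Li, W.-F. Tseng. Regret lower bound for online learning of quantum states with logarithmic loss, with applications to quantum state tomography and confidence sequences for matrix means. arXiv:2610.21273.
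13. LAIF: Autoresearch for the rest of us. arXiv:2612.01141, §10.30.21.
14. L. Orseau, T. Lattimore, S. Legg. Soft-Bayes: Prod for mixtures of experts with log-loss. ALT 2017.
15. P. Vaidya. A new algorithm for minimizing convex functions over convex sets. *Mathematical Programming*, 1996.
16. N. Karmarkar. A new polynomial-time algorithm for linear programming. *Combinatorica*, 1984.
17. M. Cohen, C. Musco, J. Pachocki. Online row sampling. APPROX 2016.
18. I. Koutis. Simple parallel and distributed algorithms for spectral graph sparsification. SPAA 2014.
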